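\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,sectsty,palatino}
\usepackage[nottoc]{tocbibind}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem}
\sectionfont{\centering\sc\normalsize}
\subsectionfont{\bf\normalsize}
\numberwithin{equation}{section}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathsf}
\newcommand{\tx}{\mathrm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mf g}
\newcommand{\n}{\mf n}
\newcommand{\w}{\mf w}
\newcommand{\sm}{\smallsetminus}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\desc}{desc}
\DeclareMathOperator{\Desc}{Desc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\vol}{vol}
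\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{center}\large\sc
Endoscopy for regular supercuspidal $L$-packets\\ in good residual characteristic
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the regular supercuspidal $L$-packets of a tamely ramified reductive $p$-adic group are stable, satisfy the endoscopic character identities, and have a unique generic member, under no hypotheses other than those used to construct them. Previously $p$ had to be large compared with both the size of the group and the ramification of the ground field. The same results hold for Kaletha's more general supercuspidal $L$-packets and the endoscopic elements that lie in the dual torus. The proof rests on a character formula that is valid at all regular semi-simple elements and does not use the exponential map.
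\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$ and let $G^*$ be a quasi-split connected reductive $F$-group that splits over a tame extension. In \cite{Kal19} Kaletha attached an explicit $L$-packet $\Pi_\varphi$ to every regular supercuspidal parameter $\varphi:W_F\to{}^LG^*$, assuming that
\begin{equation}\label{eq:hyp}
p\text{ is odd, is not bad for }G^*,\text{ and does not divide }|\pi_0(Z(G^*))|.
\end{equation}
The parameter determines a torus $S$ and a character $\theta$ of $S(F)$. The packet has one member $\pi_j$ for each rational class of admissible embeddings $j$ of $S$ into an inner form of $G^*$.

An $L$-packet should have a unique generic member, be stable, and satisfy the endoscopic character identities. In \cite[\S6]{Kal19} this is proved for toral packets, the last two properties only for large $p$; earlier cases are in \cite{DR09,DR10,KV06,DS18}. The strongest result known to us is due to Fintzen, Kaletha and Spice \cite[\S4.4]{FKS23}. They treat all regular packets, as well as the supercuspidal packets of \cite{Kal21} for endoscopic elements in $\widehat S^\Gamma$. They assume $p\geq(2+e)n$, where $e$ is the ramification index of $F/\Q_p$ and $n$ is the dimension of a faithful representation of the group. The bound ensures that the exponential map converges on all topologically nilpotent elements. Since it grows with $e$, it fails for every group and every prime once $F$ is sufficiently ramified. We show that no such bound is needed.

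\begin{mainthm}
Assume \eqref{eq:hyp} and let $\varphi$ be a regular supercuspidal parameter. For each Whittaker datum, $\Pi_\varphi$ has a unique generic member. The packet is stable across inner forms. It satisfies the endoscopic character identities for every element of $S_\varphi^+$, on every rigid inner twist, and at every strongly regular semi-simple element.

The same holds for the supercuspidal packets of \cite{Kal21}, with the endoscopic element restricted to the preimage of $\widehat S^\Gamma\subset S_\varphi$.
\end{mainthm}

The precise statement is Theorem \ref{thm:main}. It covers the whole range in which \cite{Kal19} defines the packets. For example, it applies to $\tx{Sp}_{2n}$ for all odd $p$ and to $E_8$ for all $p\geq7$, with $F/\Q_p$ arbitrarily ramified. For $E_8$ the earlier bound was $p\geq 248(2+e)$. We allow $p$ to divide the order of the Weyl group, so the identities are also proved on wildly ramified tori. Two natural extensions are not proved here: local fields of positive characteristic, and endoscopic elements outside of $\widehat S^\Gamma$ when $\varphi$ is not regular.

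Let us describe the argument. The formula of \cite{FKS23}, which builds on \cite{AS09,DS18,Spi21}, expresses the character on the topologically unipotent set as the Fourier transform of a single orbital integral. We give up such a closed expression and keep only a recursion. Following Kazhdan and Varshavsky \cite{KV06,KV12}, who treated depth zero for groups that split over an unramified extension, we replace the logarithm by an algebraic quasi-logarithm. Our main observation is Proposition \ref{pro:step}: after transport by a quasi-logarithm and Fourier transform, one step of Yu's construction becomes Harish-Chandra descent to a twisted Levi subalgebra. This is an exact identity of compactly supported functions. Descent respects endoscopic transfer by work of Langlands and Shelstad, and the Fourier transform does so by work of Waldspurger and Ng\^o. Between two steps one multiplies by a character of a twisted Levi subgroup. This is a complicated operation on the Fourier side, but it is harmless before the Fourier transform is taken, so we pass back and forth at every step. Descent on the Fourier side is reminiscent of the expansions of Kim and Murnaghan \cite{KM06}.

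In depth zero there is a second difficulty. The Springer hypothesis requires a regular element in the Lie algebra of a finite torus, and over a small residue field there may be none. We instead treat all functions on that Lie algebra at once. They are spanned by the non-central point masses and the non-central additive characters, and both kinds descend to smaller groups. Playing the support of a function against that of its Fourier transform is a familiar device; see for example \cite{BP21}.

We mention some related recent work. Chan and Oi \cite{CO25} introduce positive-depth Green functions for unramified tori and prove a reduction formula of the same shape as Proposition \ref{pro:char}. Fintzen and Kaletha \cite{FK26} explain the signs in the character formula at shallow elements by means of double covers. Fu \cite{Fu24} proves a stability theorem for Fargues--Scholze packets, and Cotner and Feng \cite{CF26} compare their parameters with Kaletha's. This gives a different route to stability in some cases. We do not use these results.

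Section \ref{sec:log} constructs quasi-logarithms simultaneously for a group and its endoscopic groups. Section \ref{sec:fam} sets up a formalism in which descent and the Fourier transform preserve endoscopic identities. Section \ref{sec:green} proves the identities on the topologically unipotent set. Section \ref{sec:pack} contains the character formula and the main theorem.

\section{Notation and assumptions}

\subsection{Assumptions on the ground field and the root datum}

Throughout, $F$ is a finite extension of $\Q_p$ with ring of integers $O_F$, residue field $k$, absolute Galois group $\Gamma$ and inertia group $I_F$. We write $\mf p$ for the maximal ideal of $F$ or of any extension of it. We fix a character $\Lambda$ of $F$ that is trivial on $\mf p$ but not on $O_F$.

We fix a torus $S$ that splits over a tame Galois extension $E/F$, and a $\Gamma$-invariant reduced root datum $(X^*(S),R,X_*(S),R^\vee)$ with Weyl group $W$, such that $R$ annihilates $X_*(S)^\Gamma$. Until \S\ref{sub:packets} we assume:
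\begin{itemize}
\item[(P)] $p$ is odd, and for every subset $R_1\subset R$ the groups $X^*(S)/\Z R_1$ and $X_*(S)/\Z R_1^\vee$ have no $p$-torsion.
\end{itemize}
By \cite[Lemma 2.12]{Her13} it is equivalent to ask that $p$ be odd and good and that the condition hold for $R_1=R$. A \emph{subsystem} is a $\Gamma$-stable subset $R_1\subset R$ that is stable under its own reflections. Its Weyl group is $W_1$. Subsystems inherit all of the above assumptions.

\subsection{Further notation}

An \emph{$R$-group} is a connected reductive $F$-group $G$ with a $\Gamma$-stable $G(\bar F)$-conjugacy class of embeddings of $S$ as a maximal torus with root system $R$. The $R$-groups are the inner forms of a quasi-split one, $G^*$. Let $\mc J(G)$ be the set of $G(F)$-classes of those embeddings in the given class that are defined over $F$. It is not empty, because elliptic tori transfer to all inner forms \cite[\S10]{Kot86}. Given $j\in\mc J(G)$ we identify $S$ with $jS$. A closed subsystem $R_1$ then gives a subgroup $G_1\supset S$ and a decomposition $\g=\g_1\oplus\n$.

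The letter $V$ stands for one of $G,\g,\g^*$, and $V_S$ and $V_1$ for the same object formed for $S$ and $G_1$. Strongly regular stable classes in $V(F)$ are $F$-points of $V_S/W$. Every strongly regular $F$-point arises from $G^*$ \cite[Corollary 2.2]{Kot82}.

A positive definite $W\rtimes\Gamma$-invariant form on $X_*(S)\otimes\Q$ gives an invariant form $B$ on the Lie algebra of each group associated to a subsystem. We use $B$ to define self-dual measures, as well as $\ad(X)$ and the Weyl discriminant for $X\in\g^*$. We do not assume that $B$ respects Moy--Prasad filtrations. With $H_\alpha=d\alpha^\vee(1)$ and $B_\alpha=B(H_\alpha,H_\alpha)/2$ we have $\la X,H_\alpha\ra=B_\alpha\,d\alpha(X)$. For a function $f$ on $\g^*(F)$ put $\hat f(Y)=\int f(X)\Lambda\la X,Y\ra dX$. The inverse transform is $f\mapsto\check f$.

We abbreviate $G(F)_{y,t}$ to $G_{y,t}$, and similarly for $\g$ and $\g^*$. All points $y$ of the building are taken to be rational. The sets $G^{\tx{tu}}=\bigcup_yG_{y,0+}$ and $\g^{\tx{tn}}=\bigcup_y\g_{y,0+}$ are open and closed \cite{AD02}. By (P) and tameness $\pi_1(G)_{I_F}$ has no $p$-torsion, so $G^{\tx{tu}}$ is the set of all topologically unipotent elements.

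Let $A\subset S(F)$ be the central lattice obtained by evaluating $X_*(S)^\Gamma$ at a uniformizer. We call an element \emph{topologically semi-simple} if it has finite order prime to $p$ modulo $A$. Given $j$, let $x$ be a point in the building of $S$ and put $K_G=S(F)G_{x,0}$. Since $S$ is tame, $S(F)/AS(F)_{0+}$ has order prime to $p$. Hence each element of $K_G$ is uniquely a commuting product of a topologically semi-simple element and an element of $G_{x,0}\cap G^{\tx{tu}}$.

We follow \cite{Kal19} for symmetric and ramified roots, the fields $F_\alpha\supset F_{\pm\alpha}$, the quadratic character $\kappa_\alpha$ of $F_{\pm\alpha}^\times$, the ramification index $e_\alpha$, the toral invariant $f(\alpha)=\pm1$, and minimally ramified $\chi$-data. Let $\lambda_\alpha$ be the Langlands constant of $F_\alpha/F_{\pm\alpha}$ for $\Lambda\circ\tr$. For $R$ it equals $-1$ when $\alpha$ is unramified. We use two known formulas. Let $e(G)$ be the Kottwitz sign and $T_G$ the minimal Levi subgroup of $G^*$. Then \cite[\S4]{Kal15}
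\begin{equation}\label{eq:eS}
e_S(G):=e(G)\,\epsilon_L(X^*(S)_\C-X^*(T_G)_\C,\Lambda)=\prod_{\alpha\in R_{\tx{sym}}/\Gamma}f(\alpha)\lambda_\alpha .
\end{equation}
Next, let $\ord_x(\alpha)$ be the set of jumps of the filtration of $\g_\alpha(F_\alpha)$ at $x$. For symmetric $\alpha$ we have \cite[Proposition 4.5.1]{Kal19}
\begin{equation}\label{eq:ord}
\ord_x(\alpha)=\begin{cases}e_\alpha^{-1}(\Z+\frac12),&\alpha\text{ unramified and }f(\alpha)=-1,\\ e_\alpha^{-1}\Z,&\text{otherwise.}\end{cases}
\end{equation}

\section{Quasi-logarithms}\label{sec:log}

Quasi-logarithms were introduced in \cite[\S1.8]{KV06} and transferred to endoscopic groups in \cite[\S5]{KV12}. We need them under hypothesis (P) and for ramified groups.

\subsection{Construction}

\begin{lem}\label{lem:form}
There is a finite $W$-invariant multiset $\Sigma\subset X^*(S)$ such that the form $q=\sum_{\mu\in\Sigma}\mu\otimes\mu$ is perfect on $X_*(S)\otimes\Z_{(p)}$. The split $\Z_{(p)}$-form of $\g$ has a perfect invariant symmetric form.
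\end{lem}
\begin{proof}
Let $X,Q,P$ be the character, root and weight lattices, localized at $p$. By (P) the map $X\to P$ is onto with kernel $X^W$, and $X/Q$ is free. The group $P/Q$ has one cyclic summand for each component of type $A_{n-1}$ with $p\mid n$. Lift the first fundamental weight of each such component to $\omega_i\in X$. The images of the $\omega_i$ in $X/Q$ are independent modulo $p$, and together with $X^W$ they generate it. So they extend to a basis by elements of $X^W$.

Thus $X$ is the direct sum of the permutation modules with bases $W\omega_i$, the root lattices of the remaining components, and a trivial module. For the permutation modules and the trivial module, put a basis into $\Sigma$. For a remaining classical component take the weights of the standard representation, and for an exceptional component take the roots. As $p$ is odd and good, the resulting form is perfect. Finally, scale $\Sigma$ by an integer prime to $p$ so that it lies in $X^*(S)$.

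We have $q(H_\alpha,\cdot)=\frac12q(H_\alpha,H_\alpha)d\alpha$, and $H_\alpha$ is primitive by (P). Hence $q(H_\alpha,H_\alpha)$ is a unit, and the invariant extension of $q$ to $\g$ is perfect.
\end{proof}

Define $\ell_0(t)=q^{-1}\big(\sum_{\mu\in\Sigma}(\mu(t)-1)\mu\big)$. Since $E/F$ is tame there is $c\in O_E$ of trace $1$. Put $\ell=\sum_{\sigma\in\tx{Gal}(E/F)}\sigma(c\,\ell_0)$. This is a $W$-equivariant $F$-morphism $S\to\mf s$, it is integral over $O_E$, and it satisfies $\ell(1)=0$ and $d\ell_1=\tx{id}$. We fix it for the rest of the paper and use it for all subsystems.

\begin{pro}\label{pro:log}
For every $R$-group $G$ the map $\ell$ extends uniquely to a $G$-equivariant $F$-morphism $\ell:G\to\g$, and $d\ell_1=\tx{id}$. The extension is integral on every split reductive model of $G$ over the ring of integers of a finite extension of $E$.
\end{pro}
\begin{proof}
Uniqueness holds because the conjugates of $S$ are dense. It shows that we may work over $\bar F$, and that we may replace $G$ by its cover $G_{\tx{sc}}\times Z(G)^\circ$. Then $S/W$ is smooth. Using $B$, view $\ell$ as a $W$-invariant $1$-form on $S$. By Solomon's theorem \cite{Sol63} it descends to $S/W$. Its pull-back along the Steinberg map $G\to S/W$ is a conjugation-invariant $1$-form on $G$, which gives the required map $G\to\g$. The differential at $1$ is equivariant and is the identity on $\mf s$, hence it is the identity.

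In a split reductive model $\mc G$, the strongly regular locus is $(\mc G/S\times S^{\tx{sr}})/W$. It is dense in both fibers, and $\ell$ is visibly defined on it. So $\ell$ is defined outside of a subset of codimension at least $2$ in the smooth scheme $\mc G$, and hence everywhere.
\end{proof}

By uniqueness, $\ell$ is compatible with the inclusions $G_1\subset G$ and with all admissible isomorphisms of maximal tori, including those between $G$ and a group associated to any subsystem.

\subsection{Compatibility with filtrations}

\begin{lem}\label{lem:filt}
Let $y$ be a point of the building of $G$ and let $t>0$.
\begin{enumerate}
\item The map $\ell:G_{y,t}\to\g_{y,t}$ is bijective and induces the Moy--Prasad isomorphism modulo depth $2t$. For $u\in G_{y,0}$ and $v\in G_{y,t}$,
\[\ell(uv)\equiv\ell(u)+d\ell_u(\ell(v))\mod\g_{y,2t}.\]
Here $d\ell_u\in\tx{End}(\g)$ preserves the filtration. It acts trivially on the graded pieces if $u\in G_{y,0+}$.
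\item The map $\ell:G^{\tx{tu}}\to\g^{\tx{tn}}$ is a measure-preserving homeomorphism. If $u\in G^{\tx{tu}}$ is regular semi-simple, then $d\alpha(\ell(u))/(\alpha(u)-1)\in1+\mf p$ for each root $\alpha$ of its centralizer.
\item The map $\ell$ sends $G_{y,0}\cap G^{\tx{tu}}$ onto $\g_{y,0}\cap\g^{\tx{tn}}$. It induces an equivariant morphism from the reductive quotient at $y$ to its Lie algebra.
\end{enumerate}
\end{lem}
\begin{proof}
Pass to a finite extension of $E$ over which $y$ is hyperspecial. The filtrations become the congruence filtrations of a split reductive model. Since $G$ is tame, the filtrations over $F$ are recovered by taking $F$-points (for $t>0$ in the case of the group). So (1) follows from Taylor's formula and Hensel's lemma, and the same argument works over unramified extensions of $F$.

By (1), the map in (2) is a surjective local homeomorphism that preserves measures. If $\ell(u)$ is regular semi-simple, then $u$ lies in its centralizer, and $\ell$ is injective on the topologically unipotent elements of that torus. An open map that is injective over a dense subset is injective. The Laurent polynomial $d\alpha\circ\ell$ on $S$ changes sign under the reflection in $\alpha$. As $p\neq2$, it is $\alpha-1$ times an integral Laurent polynomial, and the value of the latter at $1$ is $1$. This proves (2).

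Each of the two sets in (3) is the union of the depth $0+$ subgroups at the points near $y$. The last claim follows from (1) over the maximal unramified extension.
\end{proof}

Now let $V$ be $\g$ or $\g^*$. We call $z\in V_S(F)$ \emph{generic of depth $b$ relative to $R_1$} if it has depth at least $b$, and its root values ($d\alpha(z)$, respectively $\la z,H_\alpha\ra$) vanish for $\alpha\in R_1$ and have valuation $b$ for $\alpha\notin R_1$. Put $\delta(z)=|\det(\ad(z)|\n)|^{1/2}$.

\begin{lem}\label{lem:hensel}
Let $z$ be as above and let $y,y'$ lie in the building of $G_1$. Let $X$ lie in both $V_{1,y,b}$ and $z+V_{1,y',b+}$.
\begin{enumerate}
\item The image of $X$ in $V_S/W_1$ lies in the image of $z+V_S(\bar F)_{b+}$, and $|\det(\ad(X)|\n)|^{1/2}=\delta(z)$.
\item For $t>0$ the action map is a bijection
\[G_{y,t}\times^{G_{1,y,t}}(X+V_{1,y,b+t})\to X+V_{y,b+t}.\]
\item If $V=\g^*$ and $b=-r$, then $\vol(\n_{y,r/2+})\,|\n_{y,r/2:r/2+}|^{1/2}=\delta(z)^{-1}$.
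\end{enumerate}
\end{lem}
\begin{proof}
Over an extension making $y$ and $y'$ hyperspecial, Lemma \ref{lem:form} identifies $\g^*$ with $\g$ compatibly with the filtrations. After scaling, $X-z$ is topologically nilpotent, which gives (1). It also follows that the bracket with $X$ maps each graded piece of $\n$ at $y$ bijectively onto the piece of $\n$ or $\n^*$ shifted by $b$. This descends to $F$, and (2) follows by successive approximation. For (3), the lattices $\n_{y,r/2}$ and $\n_{y,r/2+}$ are dual to each other under $\Lambda\la z,[\cdot,\cdot]\ra$. The self-dual measure of this pairing is $\delta(z)$ times that of $B$.
\end{proof}

\section{Families of invariant distributions}\label{sec:fam}

\subsection{Summable functions}

Let $K\subset G(F)$ be an open subgroup that contains $A$ and is compact modulo $A$. Let $f$ be a locally constant $K$-invariant function on $V(F)$ whose support is compact (modulo $A$, if $V=G$). For a larger such group $K'$ put $\Ind f=\sum_{g\in K'/K}gf$.

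We call $f$ \emph{summable} if for each test function $h$ the integral $\int(gf)h$ vanishes for all but finitely many $g\in G(F)/K$. Then $\sum_{g\in G(F)/K}gf$ is an invariant distribution. Distributions of this kind are used in \cite{Wal21}. When it is represented by a function, we denote by $\Phi[f]$ the product of that function with the square root of the absolute value of the Weyl discriminant.

If $f$ is the character of a finite-dimensional representation of $K$ whose compact induction $\pi$ is admissible, then $f$ is summable and $\Phi[f]$ is the normalized character of $\pi$. To see this, compute the trace of the finite-rank operator $\pi(h)$ on the direct sum indexed by $G(F)/K$.

Summability is preserved by the Fourier transform, by multiplication with locally constant invariant functions, and by transport along $\ell:G^{\tx{tu}}\to\g^{\tx{tn}}$. The first of these shows that on $\g$ and $\g^*$ our distributions are Fourier transforms of compactly generated invariant distributions. So they are represented by functions, and $\Phi[f]$ is locally bounded \cite{HC99}.

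Let $R_1$ be a closed subsystem. Let $f_1$ be a function on $V_1(F)$ as above, relative to a subgroup $K_1\subset K\cap G_1(F)$. Assume that on the support of $f_1$ the function $|\det(\ad(X)|\n)|^{1/2}$, respectively $|\det(\tx{Ad}(X)-1|\n)|^{1/2}$, is a non-zero constant $\delta$. Extending functions on $V_1(F)$ by zero to $V(F)$, define
\[\desc f_1(X)=\sum_{g\in K/K_1}f_1(g^{-1}X),\qquad \Desc\Phi_1(X)=\sum_{g\in G(F)/G_1(F)}\Phi_1(g^{-1}X).\]
The action map $K\times^{K_1}V_1(F)\to V(F)$ is \'etale and proper over the support of $f_1$, so $\desc f_1$ is locally constant. The operations $\desc$ and $\Ind$ are transitive in the obvious sense.

\begin{lem}\label{lem:desc}
If $f_1$ is summable, so is $\desc f_1$, and $\Phi[\desc f_1]=\delta\cdot\Desc\Phi[f_1]$.
\end{lem}
\begin{proof}
For a test function $h$ put $\Psi(g)=\int_{V_1(F)}f_1(X)h(gX)dX$. The Jacobian of the action map is $\delta^2$, so
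\[\int(g\desc f_1)\,h=\delta^2\vol(K_1/A)^{-1}\int_{gK/A}\Psi .\]
By Harish-Chandra's compactness lemma \cite[Lemmas 19 and 25]{HC70}, the support of $\Psi$ is compact modulo $G_1(F)$. The function $\Psi$ is left invariant under an open subgroup. On each coset $gG_1(F)$ its support is compact modulo $A$, because $f_1$ is summable. Hence its support is compact modulo $A$, and $\desc f_1$ is summable. The resulting distribution sends $h$ to the integral over $g\in G(F)/G_1(F)$ of $\delta^2$ times the value at $h(g\,\cdot)$ of the distribution of $f_1$. The same change of variables, read backwards, gives the formula.
\end{proof}

\subsection{Review of transfer factors}\label{sub:tf}

Fix $a$-data $(a_\alpha)$ and minimally ramified $\chi$-data for $R$, and put
\[\Delta_{II}^R(t)=\prod_{\alpha\in R/\Gamma,\ \alpha(t)\neq1}\chi_\alpha\Big(\frac{\alpha(t)-1}{a_\alpha}\Big),\qquad t\in S(F).\]
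For $s\in\widehat S^\Gamma$ let $R_s=\{\alpha\in R\mid\alpha^\vee(s)=1\}$, with Weyl group $W_s$. The quasi-split $R_s$-group $H$ is an endoscopic group of every $R$-group $G$. When $V=G$ we assume given an $L$-embedding $\eta:{}^LH\to{}^LG$ extending this datum.

Let $\Delta$ be any normalization of the transfer factor of \cite{LS87}, in the version $\Delta'$ of \cite{KS12} and without the term $\Delta_{IV}$. Fix a maximal torus $T\subset G$, which may be wild, an admissible isomorphism with a torus of $H$, $a$-data $(b_\alpha)$, and minimally ramified $\chi$-data for $T$. The latter exist because $p\neq2$. On $T$, $\mf t$ and $\mf t^*$ the transfer factor is respectively
\begin{equation}\label{eq:tf}
\begin{gathered}
\Delta_T\,\mu_T(\gamma)\prod\chi_\alpha\Big(\frac{\alpha(\gamma)-1}{b_\alpha}\Big),\\
\Delta_T\prod\kappa_\alpha\Big(\frac{d\alpha(X)}{b_\alpha}\Big),\qquad
\Delta_T\prod\kappa_\alpha\Big(\frac{\la X,H_\alpha\ra}{b_\alpha}\Big).
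\end{gathered}
\end{equation}
The products run over the symmetric $\Gamma$-orbits of roots outside of $H$. The constant $\Delta_T$ collects $\Delta_I$, $\Delta_{III_1}$ and the normalization, and $\mu_T=\Delta_{III_2}$ is a character of $T(F)$. The third expression is our definition of the factor on $\g^*$. For $T=jS$ with the fixed data we write $\Delta(j)$ and $\mu_S$. Then $\Delta(j')=\Delta(j)\la\inv(j,j'),s\ra$.

Let $\gamma(\g)$ be the Weil index of $Y\mapsto\Lambda(B(Y,Y)/2)$. By \cite[\S4]{Kal15}, for every $T$ as above,
\begin{equation}\label{eq:weil}
\gamma(\g)/\gamma(\mf h)=\big(e_S(G)/e_S(H)\big)\prod\kappa_\alpha(B_\alpha).
\end{equation}
In particular the last product does not depend on $T$. It is the constant by which the factors on $\g^*$ and $\g$ differ when these spaces are identified using $B$.

For tame $T$ and $\eta$, the character $\mu_T$ is trivial on topologically unipotent elements \cite{KV12}. We need a version for wild tori.

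\begin{lem}\label{lem:nu}
There is a character $\nu$ of $(H/H_{\tx{der}})(F)$ such that $\mu_T(u)=\nu(u)$ for all $T$ and all topologically unipotent $u\in T(F)$.
\end{lem}
\begin{proof}
After conjugating $\eta$ we may assume that $\widehat H$ and $\widehat G$ have the same pinned torus $\widehat T$, and that the pinning of $\widehat H$ is part of a Chevalley basis of $\widehat G$. Let $\mc N$ be the group generated by $\widehat T[4]$ and the Tits group of $\widehat G$. It contains the Tits group of $\widehat H$, and $\mc N\cap\widehat T=\widehat T[4]$. For $\sigma\in W_F$ write $\eta(1\rtimes\sigma)=t_\sigma n_\sigma\rtimes\sigma$, with $n_\sigma$ in the Tits group and $t_\sigma\in\widehat T$. This element preserves the pinning of $\widehat H$, while $n_\sigma\rtimes\sigma$ permutes the Chevalley basis up to signs. Hence $t_\sigma^2\in Z(\widehat H)$.

Minimally ramified $\chi$-data take values in the fourth roots of unity. So the embeddings of ${}^LT$ into ${}^LH$ and ${}^LG$ defined in \cite[\S2.6]{LS87} send $W_F$ into $\mc N\rtimes W_F$. The cocycle that compares them, which is the parameter of $\mu_T$, therefore has fourth power $\sigma\mapsto t_\sigma^4\in Z(\widehat H)$. This does not depend on $T$. Put $n=4|\pi_0(Z(\widehat H))|$, which is prime to $p$ by (P). We conclude that $\mu_T^n$ is the pull-back of a character $\nu_0$ of $(H/H_{\tx{der}})(F)$ that is independent of $T$. Let $p^N$ kill $\nu_0$ on the topologically unipotent elements, choose $m$ with $nm\equiv1\bmod p^N$, and put $\nu=\nu_0^m$. Then $\mu_T(u)/\nu(u)$ has $p$-power order and trivial $n$-th power.
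\end{proof}

\subsection{Families and descent}

A \emph{family} $\Phi$ for $R$ on $V$ assigns to each $R$-group $G$ and each $j\in\mc J(G)$ a class function $\Phi_j$ on the strongly regular elements of $V(F)$, compatibly with isomorphisms. It is \emph{stable} if $\sum_{j\in\mc J(G)}\Phi_j(X)$ depends only on the image of $X$ in $V_S/W$, and not on $G$. We then call this sum $S\Phi(X)$. Families $\Phi$ for $R$ and $\Phi^s$ for $R_s$ \emph{match} if both are stable and, for all $G$ and $X$,
\begin{equation}\label{eq:match}
\sum_{j\in\mc J(G)}\Delta(j)\Phi_j(X)=\sum_{X_H}\Delta(X_H,X)\,S\Phi^s(X_H).
\end{equation}
Here $X_H$ runs over the $F$-points of $V_S/W_s$ above the image of $X$. The condition does not depend on the normalization of $\Delta$.

We apply descent at an element $z\in V_S(F)$ of one of two kinds.
\begin{itemize}
\item[(L)] $V$ is $\g$ or $\g^*$ and $z$ is generic of depth $b$ relative to $R_1$. For each symmetric $\alpha\notin R_1$, the root value of $z$ divided by $a_\alpha$ is killed by $\kappa_\alpha$.
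\item[(G)] $V=G$, $z$ is topologically semi-simple, and $R_1=\{\alpha\mid\alpha(z)=1\}$.
\end{itemize}
A class is \emph{near $z$} if it has a representative in $z+V_S(\bar F)_{b+}$, respectively in $z\,S(\bar F)_{0+}$. In case (G), if $Q$ is a function or a family on $\g_1$ supported on $\g_1^{\tx{tn}}$, we write $[z\cdot Q]$ for the one on $G_1$ that is supported on $zG_1^{\tx{tu}}$ and sends $zu$ to $Q(\ell(u))$.

\begin{pro}\label{pro:descent}
In case (L), let $\Phi_1$ and $\Phi_1^s$ be matching families for $R_1$ and $R_1\cap R_s$ that are supported near $z$. Then $\Desc\Phi_1$ and $\Desc\Phi_1^s$ match.

In case (G), let $Q$ and $Q^s$ be matching families on the Lie algebra for $R_1$ and $R_1\cap R_s$, supported on topologically nilpotent elements. Then
\[\Delta_{II}^R(z)\Desc[z\cdot Q]\qquad\text{and}\qquad\Delta_{II}^{R_s}(z)\mu_S(z)^{-1}\Desc[z\cdot(\nu\circ\ell^{-1})^{-1}Q^s]\]
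match.
\end{pro}
\begin{proof}
Fix a strongly regular $X\in V(F)$ with centralizer $T$. An $F$-point $X_1$ of $V_S/W_1$ above $X$ is the same as a $\Gamma$-stable $W_1$-orbit of admissible isomorphisms $S\to T$ over $\bar F$. It determines a subgroup $G_1\supset T$ together with the structure of an $R_1$-group on it. The terms of $\sum_j(\Desc\Phi_1)_j(X)$ are indexed by pairs consisting of $j\in\mc J(G)$ and a coset $gG_1(F)$ with $g^{-1}X\in V_1$. Sending such a pair to $j_1=\tx{Ad}(g)\circ j$ identifies them with the pairs $(X_1,j_1)$, where $j_1\in\mc J(G_1)$. Thus
\begin{equation}\label{eq:sdesc}
\sum_j(\Desc\Phi_1)_j(X)=\sum_{X_1}S\Phi_1(X_1).
\end{equation}
This proves stability in both cases, for $R$ and for $R_s$.

Let $W_{1,s}$ be the Weyl group of $R_1\cap R_s$ and let $\Delta_1$ be a Lie algebra transfer factor for $G_1$ and this subsystem. Let $X'$ be an $F$-point of $V_S/W_{1,s}$ above $X_1$ that is near $z$, with image $X_H$ in $V_S/W_s$. In case (L) we claim that
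\begin{equation}\label{eq:key}
\Delta(X_H,X)/\Delta(j_1)=\Delta_1(X',X)/\Delta_1(j_1).
\end{equation}
In case (G), with $X=zu$ and $X'=zu'$, we claim the same formula with right hand side
\[\frac{\Delta_{II}^R(z)}{\Delta_{II}^{R_s}(z)}\,\mu_S(z)\,\nu(u')\,\frac{\Delta_1(\ell(u'),\ell(u))}{\Delta_1(j_1)}.\]

First, the quotient of the two sides is constant as $X$ varies near $z$ in a fixed torus. Indeed, consider \eqref{eq:tf}. A root outside of $R_1$ contributes a constant, because its argument varies only by $1+\mf p$ and the characters are tame. A root in $R_1$ contributes equally to both sides; in case (G) this is Lemma \ref{lem:filt}(2). The remaining factor $\mu_T(u)$ equals $\nu(u')$ by Lemma \ref{lem:nu}.

Second, the constant does not depend on the torus. This is the descent theorem \cite[Theorem 1.6.A and Lemma 3.5.A]{LS90}. It says that as $X$ and $X'$ tend to $z$, the quotient of $\Delta$ by the transfer factor of the centralizers tends to a limit that is independent of the torus. The Lie algebra case follows from the group case by exponentiating small square multiples. Third, on the torus $j_1S$ the constant is $1$, by \eqref{eq:tf} and the condition on $a_\alpha$ in (L). This proves the claim.

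Now expand the left side of \eqref{eq:match} over the pairs $(X_1,j_1)$. The ratio $\Delta(j_1)/\Delta_1(j_1)$ depends only on $X_1$, so we may apply the matching hypothesis in each $G_1$. Expand the right side using \eqref{eq:sdesc} for $R_s$. Both sides become sums over the $F$-points $X'$ of $V_S/W_{1,s}$ above $X$, and the claim says that they agree term by term.
\end{proof}

\subsection{Fourier transforms and Whittaker coefficients}\label{sub:four}

For a family $\Phi_j=\Phi[f_j]$ on $\g^*$, with each $f_j$ summable, define a family on $\g$ by
\[(\mc F\Phi)_j=e_S(G)\,\Phi[\hat f_j].\]

\begin{pro}\label{pro:four}
Two such families $\Phi$ and $\Phi^s$ match if and only if $\mc F\Phi$ and $\mc F\Phi^s$ match.
\end{pro}
\begin{proof}
Identify each Lie algebra with its dual using $B$. By the Weyl integration formula, \eqref{eq:match} says that the distribution on the left is the transfer of the stable distribution given by $S\Phi^s$. Stability across inner forms is the case $s=1$. Waldspurger's theorem \cite[\S1]{Wal97}, which is unconditional by \cite{Wal06,Ngo10}, states that the Fourier transform preserves stable distributions, and that if $D$ is the transfer of $D_H$ then $\gamma(\g)\hat D$ is the transfer of $\gamma(\mf h)\hat D_H$. Now use \eqref{eq:weil}. The converse is the same statement for $\Lambda^{-1}$.
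\end{proof}

Fix a pinning of $G^*$, and let $\w$ be the Whittaker datum determined by it and $\Lambda$. Each regular stable class $X$ in the dual Lie algebra of $G^*$ contains a unique rational class $X_\w$ whose splitting invariant, for the $a$-data $\la X,H_\alpha\ra$, is trivial. It is the class that meets the Kostant section attached to the pinning \cite{Kot99}.

Suppose a distribution is, near $0$, a combination of Fourier transforms of nilpotent orbital integrals. Let $c_\w$ be the coefficient of the regular orbit attached to $\w$. It is normalized so that for the pull-back of a character under $\exp$ it is the dimension of the space of $\w$-Whittaker functionals \cite{MW87}. For the Fourier transform of the normalized orbital integral at $X$, Shelstad's formula \cite{She89} gives $c_\w=1$ if $X$ is conjugate to $X_\w$, and $c_\w=0$ otherwise; compare \cite[\S4]{DR10}. Therefore
\begin{equation}\label{eq:cw}
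c_\w(\Phi[\hat f])=\int_{(\mf s^*/W)(F)}\Phi[f](X_\w)\,dX,
\end{equation}
where $dX$ is locally the self-dual measure of a Cartan subalgebra.

For a stable family $Q=\mc F\Phi$ on $\g$ define
\[m(Q)=\int_{(\mf s^*/W)(F)}S\Phi(X)\,dX .\]
By \eqref{eq:cw}, $m(Q)$ depends only on the germ of $SQ$ at $0$. By \eqref{eq:sdesc}, $m(\mc F\Desc\Phi_1)=m(\mc F\Phi_1)$.

\section{Green functions}\label{sec:green}

\subsection{Review of Yu's construction}\label{sub:yu}

A \emph{factorization} of a character $\theta$ of $S(F)$ consists of Levi subsystems $R^0\subset\dots\subset R^d=R$, real numbers $0<r_0<\dots<r_{d-1}$, and a decomposition $\theta=\phi_{-1}\phi_0\cdots\phi_d$, subject to the following conditions.
\begin{enumerate}
\item Inertia preserves a positive system in $R^0$, and $\phi_{-1}$ is trivial on $S(F)_{0+}$.
\item For $i\geq0$, $\phi_i$ comes from a character of $D^i(F)$, where $D^i$ is the quotient of $S$ by the subtorus generated by the coroots of $R^i$.
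\item For $0\leq i<d$, the restriction of $\phi_i$ to $D^i(F)_{r_i}$ is represented by an element $Z_i\in\tx{Lie}^*(D^i)(F)_{-r_i}$ with $\ord\la Z_i,H_\alpha\ra=-r_i$ for all $\alpha\in R^{i+1}\sm R^i$.
\end{enumerate}
We allow $R^i=R^{i+1}$. Intersecting with a subsystem $R_1$ then gives a factorization relative to $R_1$. Under (P), Kaletha's Howe factorization \cite[Proposition 3.6.7]{Kal19} provides such data for the characters that arise from supercuspidal parameters.

We fix a factorization. We take $a_\alpha=\la Z_i,H_\alpha\ra$ for $\alpha\in R^{i+1}\sm R^i$, and we take units $a_\alpha$ for $\alpha\in R^0$, where all symmetric roots are unramified. Put $r_\alpha=-\ord(a_\alpha)$. We take the minimally ramified $\chi$-data $\chi'$ with $\chi'_\alpha(-2a_\alpha^{-1})=\lambda_\alpha$ for ramified symmetric $\alpha$ \cite[\S4.7]{Kal19}.

For each $G$ and $j\in\mc J(G)$ we recall a class function $\tau=\tau_{j,\theta}^G$ on $K_G$. Suppose first that $d=0$. Let $\ms G\supset\ms S$ be the reductive quotients of $G$ and $S$ at $x$. By \cite[Lemma 4.9.1]{Kal19},
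\[e_S(G)=(-1)^{\tx{rk}_k\ms G-\tx{rk}_k\ms S}.\]
Then $\tau$ is $e_S(G)\phi_0$ times the extension to $K_G$ of the Deligne--Lusztig character of $\phi_{-1}$. It is computed in \cite[\S3.4.4]{Kal19}, and the formula given there can be written as
\begin{equation}\label{eq:dl}
\tau=e_S(G)\,\phi_0\sum_t\phi_{-1}(t)\desc[t\cdot(Q^{\ms C}_{\ms S}\circ\ell^{-1})].
\end{equation}
Here $t$ runs over the topologically semi-simple elements of $S(F)$, $C$ is the connected centralizer of $t$, $Q^{\ms C}_{\ms S}$ is the inflated Green function of its reductive quotient, and $\desc$ goes from $K_C$ to $K_G$. To pass from the finite group to this form one uses two standard facts. Topologically semi-simple elements that are congruent modulo $G_{x,0+}$ are conjugate under it, and $\ms C$ is the connected centralizer of $t$ in $\ms G$.

Now let $d>0$. Write $G',\tau',Z,r$ for $G^{d-1},\tau^{G^{d-1}},Z_{d-1},r_{d-1}$, and $\g=\g'\oplus\n$. For $y$ in the building of $G'$ let $J_y\supset J_{y,+}$ be Yu's groups $(G',G)_{y,(r,r/2)}$ and $(G',G)_{y,(r,r/2+)}$. Put $\psi(v)=\Lambda\la Z,\ell(v)\ra$. This is a character of $J_{y,+}$, and it makes $\ms V_y=J_y/J_{y,+}\cong\n_{y,r/2:r/2+}$ a symplectic space over $\mathbb F_p$. Let $\omega$ be the Weil--Heisenberg representation of $K_{G'}\ltimes J_x$ from \cite[\S11]{Yu01}.

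By induction, $\tau'(gv)=\tau'(g)\psi(v)$ for $v\in G'_{x,r}$. For a function $f$ with this property put $(f\otimes\omega)(gv)=f(g)\tr\omega(g\ltimes v)$, for $g\in K_{G'}$ and $v\in J_x$. Define
\[\tau=\phi_d\cdot\Ind_{K_{G'}J_x}^{K_G}(\tau'\otimes\omega).\]
Suppose the depth-zero term is the character of a cuspidal representation. By induction in stages, the compact induction of $\tau$ is then the supercuspidal representation $\pi_{(j,\theta)}$, possibly reducible, given by Yu's original construction. It does not depend on the factorization \cite{HM08,Kal19,Kal21}. A step with $G'=G$ only multiplies by $\phi_d$.

We need two properties of $\omega$. They use that Yu's identification of $J_x/\ker\psi$ with a Heisenberg group is the restriction of one defined over a tame splitting field, which sends each root subgroup outside of $G'$ into $\ms V_x\times\{0\}$ \cite[\S11]{Yu01}, \cite[\S3.3]{HM08}.

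For the first, let $y$ lie in a chamber of the building of $G'$ that has $x$ in its closure. Take $y$ so close to $x$ that $G_{x,t+}\subset G_{y,t+}\subset G_{y,t}\subset G_{x,t}$ for $t=0,r/2,r$. Put $P=G'_{y,0+}$.

\begin{lem}\label{lem:w1}
Let $f$ be a class function on $P$ with $f(uv)=f(u)\psi(v)$ for $v\in G'_{x,r}$. On $PJ_x$ the function $f\otimes\omega$ is induced from the class function $f_y$ on $PJ_y$ that vanishes outside of $PJ_{y,+}$ and satisfies $f_y(uv)=|\ms V_y|^{1/2}f(u)\psi(v)$ for $u\in P$, $v\in J_{y,+}$.
\end{lem}
\begin{proof}
The image $L$ of $J_{y,+}$ in $\ms V_x$ is isotropic and $P$-stable, and $L^\perp$ is the image of $J_y$. The group $P$ acts trivially on $L^\perp/L=\ms V_y$. By \cite[Theorem 2.4(b)]{Ger77}, the restriction of $\omega$ to $P\ltimes J_x$ is induced from the Heisenberg representation of $L^\perp/L$ with $P$ acting trivially. The sign character that occurs in that theorem is trivial on the pro-$p$-group $P$. The group $J_{y,+}$ acts in the inducing representation by a character, and this character is $\psi$: over a tame splitting field of a torus whose apartment contains $x$ and $y$, both agree on the factor from $G'$ and both are trivial on the other root subgroups. Finally, the character of the Heisenberg representation is supported on the center.
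\end{proof}

For the second property we recall the following characters of $S(F)$ from \cite[\S\S4.3, 4.7]{Kal19}, in the notation of \cite[\S3]{FKS23}. They depend on $j$ and are trivial on $S(F)_{0+}$.
\begin{itemize}
\item $\epsilon_\sharp(t)$ is a product over the $\Gamma\times\{\pm1\}$-orbits of roots $\alpha\notin R^0$ with $r_\alpha/2\in\ord_x(\alpha)$. The factor is the value at $\alpha(t)$ of the quadratic character of $k_{F_\alpha}^\times$ if $\alpha$ is asymmetric, and of the norm-one subgroup $k_{F_\alpha}^1$ if $\alpha$ is symmetric.
\item $\epsilon_f(t)$ is the product of $f(\alpha)$ over the ramified symmetric $\Gamma$-orbits with $\alpha(t)\equiv-1$.
\end{itemize}
No ramified symmetric root contributes to $\epsilon_\sharp$. Indeed, $a_\alpha$ has trace zero, so $e_\alpha r_\alpha$ is odd, and \eqref{eq:ord} gives $r_\alpha/2\notin\ord_x(\alpha)$. Put $\epsilon_j=\epsilon_\sharp\epsilon_f$. For topologically semi-simple $t$ put
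\[\zeta(t)=\epsilon_\sharp(t)\,(-1)^{\#\{\alpha\in R_{\tx{sym}}/\Gamma\ \mid\ \alpha(t)\neq1,\ r_\alpha/2\in\ord_x(\alpha)\}},\]
and let $\zeta'(t)$ be the contribution to $\zeta(t)$ of the roots outside of $R^{d-1}$.

\begin{lem}\label{lem:w2}
Let $t\in S(F)$ be topologically semi-simple, with connected centralizers $C\subset G$ and $C'\subset G'$. The centralizer of $t$ in $J_x$ is the analogous group $J_x^C$ for $C$. For topologically unipotent $u\in C'_{x,0}$ and $v\in J_x^C$,
\[\tr\omega(tu\ltimes v)=\zeta'(t)\tr\omega^C(u\ltimes v).\]
\end{lem}
\begin{proof}
The first claim is checked root by root over $E$. We have an orthogonal decomposition $\ms V_x=\ms V_x^C\oplus\ms V'$, where $t$ has no fixed vectors in $\ms V'$, and $\omega$ factors accordingly as a tensor product. If $g-1$ is invertible on $\ms V'$, the trace of $g$ in the Weil representation is the Legendre symbol of $(-1)^{\dim\ms V'/2}\det(g-1)$ \cite{Ger77,Tho08}. It is therefore the same for $g=tu$ and $g=t$.

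The space $\ms V'$ is the sum of one line over $k_{F_\alpha}$ for each $\Gamma$-orbit of roots $\alpha\notin R^{d-1}$ with $\alpha(t)\neq1$ and $r/2\in\ord_x(\alpha)$. The element $t$ acts on this line by $\alpha(t)$. The trace formula gives $\sgn_{k_{F_\alpha}^\times}(\alpha(t))$ for a pair of opposite asymmetric orbits, and $-\sgn_{k^1_{F_\alpha}}(\alpha(t))$ for a symmetric orbit.
\end{proof}

Define $q=q^G_{j,\theta}$ on $\g(F)$ by $q(\ell(u))=e_S(G)\tau(u)$ for $u\in K_G\cap G^{\tx{tu}}$, and by zero elsewhere. It does not depend on $\phi_{-1}$. We shall prove that it is summable, and we call $Q^R_j=\Phi[q]$ the \emph{Green family} of $\theta$. For any function $f$ on $\g(F)$ we put $f^*=e_S(G)^{-1}\check f$, so that $\Phi[f]=\mc F\Phi[f^*]$.

\subsection{Depth zero}

In this subsection $R=R^0$. Let $\bar\g$ be the Lie algebra of $\ms G$ and let $\bar{\mf s}=\mf s(F)_{0:0+}$.

The cocharacter lattice of $\ms S$ is $X_*(S)^{I_F}$. The roots of $\ms G$ are restrictions of elements of $R$, and its coroots are sums over inertia orbits, possibly doubled. Since inertia acts through a group of order prime to $p$, the group $\ms G$ inherits (P). By Lemma \ref{lem:form}, $\bar\g$ has a non-degenerate invariant symmetric form over $\bar k$. Two such forms differ by a self-adjoint automorphism, which has a self-adjoint square root. So these forms are a single orbit of the connected group $\tx{Aut}_{\ms G}(\bar\g)$, and by Lang's theorem one of them is defined over $k$.

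The reduction of $\ell$ is equivariant and its differential at $1$ is the identity. Contracting by a cocharacter, we see that it maps the unipotent radical of each Borel subgroup isomorphically onto its Lie algebra. It thus identifies the two Springer resolutions, and hence the unipotent and nilpotent varieties, which are normal; compare \cite[\S1.8]{KV06}.

Deligne--Lusztig induction $\rho$ is the linear map from functions on $\bar{\mf s}$ to functions on $\bar\g(k)$ defined as follows. Let $\bar z\in\bar{\mf s}$ have centralizer $\ms M$ and indicator function $1_{\bar z}$. Then $\rho(1_{\bar z})$ is the sum of the $\ms G(k)/\ms M(k)$-conjugates of the function $\bar z+N\mapsto Q^{\ms M}_{\ms S}(\ell^{-1}N)$, where $N\in\tx{Lie}(\ms M)(k)$ is nilpotent. We use the following theorem of Springer, Kazhdan and Letellier \cite[\S6.2]{Let05}. For $p$ good and the unitary Fourier transforms attached to an invariant form,
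\begin{equation}\label{eq:let}
\tx{FT}_{\bar\g}\circ\rho=(-1)^{\tx{rk}_k\ms G-\tx{rk}_k\ms S}\,\rho\circ\tx{FT}_{\bar{\mf s}}.
\end{equation}
For induction from a torus no condition on the size of $k$ is needed, thanks to \cite{Lus90,Sho95}; see also \cite[Appendix A]{KV06}. We inflate $\rho(f)$ to a $K_G$-invariant function $\rho^G(f)$ supported on $\g_{x,0}$.

\begin{pro}\label{pro:dz}
For every function $f$ on $\bar{\mf s}$, the function $\rho^G(f)$ is summable. For every $s\in\widehat S^\Gamma$, the families $\Phi[\rho(f)]$ for $R$ and for $R_s$ match. Moreover $m(\Phi[\rho(f)])=f(0)$.
\end{pro}
\begin{proof}
We induct on $|R|$, the case $R=\emptyset$ being trivial. The claims are linear in $f$. We prove them for two kinds of functions.

First let $f=1_{\bar z}$, where $R_1=\{\alpha\in R\mid d\alpha(\bar z)=0\}$ is not all of $R$. By (P) and tameness, $\bar z$ lifts to an element $z\in\mf s(F)_0$ that is killed by $R_1$. It satisfies (L) with $b=0$, because the symmetric roots are unramified and the $a_\alpha$ are units. The reductive quotient of $G_1$ is $\ms M$. The definition of $\rho$ and Lemma \ref{lem:hensel}(2), with small $t$, give
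\[\rho^G(f)=\desc\rho^{G_1}(f),\]
and $\rho^{G_1}(f)$ is supported near $z$. The same holds for $R_s$. Summability and matching follow by induction from Lemma \ref{lem:desc} and Proposition \ref{pro:descent}. The family vanishes near $0$, so $m=0=f(0)$.

Next let $f=\Lambda\la\bar z,\cdot\ra$, where $\bar z\in\bar{\mf s}^*$ and $R_1=\{\alpha\in R\mid\la\bar z,H_\alpha\ra=0\}$ is not all of $R$. Lift $\bar z$ to $z\in\mf s^*(F)_0$ in the same way. Identify $\bar\g^*$ with $\bar\g$. By \eqref{eq:let}, $\rho^G(f)^*$ is the inflation of $\rho(1_{\bar z})$ to $\g^*_{x,0}$, multiplied by $\vol(\g_{x,0+})|\bar\g(k)|^{1/2}|\bar{\mf s}|^{1/2}$. The same is true for $G_1$. Lemma \ref{lem:hensel}(2) and (3) give
\[\rho^G(f)^*=\delta(z)^{-1}\desc\big(\rho^{G_1}(f)^*\big).\]
Summability and matching follow by induction as before, now using Proposition \ref{pro:four} twice. By \S\ref{sub:four} the value of $m$ is the same as for $R_1$, namely $f(0)$.

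It remains to see that these functions span. Let $h$ be orthogonal to all of them. Then $h$ is supported on the common kernel $\bar{\mf z}\subset\bar{\mf s}$ of the roots, and its Fourier transform is supported on the annihilator of the coroots. So $h$ is invariant under translation by the $k$-points of the span of the sums $\sum_{\beta\in I_F\alpha}H_\beta$. Since inertia preserves a positive system, $d\alpha$ takes the value $1$ or $2$ on this sum. As $p$ is odd, these translations do not preserve $\bar{\mf z}$. Hence $h=0$.
\end{proof}

\subsection{Positive depth}

\begin{pro}\label{pro:step}
Let $d>0$ and $\phi_d=1$, and let $q'$ be the function attached to $\tau'$. Then $q'^*$ is supported on the $K_{G'}$-conjugates of $Z+\g'^*_{y,(-r)+}$, and
\[q^*=\delta(Z)^{-1}\desc(q'^*).\]
\end{pro}
\begin{proof}
Let $y$ and $P$ be as in Lemma \ref{lem:w1}. We write $\Ind_P$ for induction from $PA$, and similarly for $PJ_y$. The image of $P$ in $K_{G'}/A$ is a Sylow pro-$p$-subgroup. So $n=\Ind_P^{K_{G'}}(1_P)$ is positive exactly on the topologically unipotent elements of $K_{G'}$, and it is invariant under translation by $G'_{x,0+}$. Put $f=(\tau'/n)|_P$. Then $\Ind_P^{K_{G'}}f$ is the restriction of $\tau'$ to the topologically unipotent set. The projection formula and Lemma \ref{lem:w1} show that $\Ind_{PJ_y}^{K_G}f_y$ is the corresponding restriction of $\tau$. Put $h=f\circ\ell^{-1}$ and $h_y=f_y\circ\ell^{-1}$. We obtain
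\begin{equation}\label{eq:ind}
q'^*=\Ind_P^{K_{G'}}\check h,\qquad q^*=\Ind_{PJ_y}^{K_G}\check h_y .
\end{equation}

By Lemma \ref{lem:filt}(1), $h(Y+Y_1)=h(Y)\Lambda\la Z,Y_1\ra$ for $Y_1\in\g'_{y,r}$. Hence $\check h$ is supported on $\Omega=Z+\g'^*_{y,(-r)+}$, which is the first claim.

We now compute $h_y$. Every element of $PJ_{y,+}$ can be written as $uv$ with $u\in P$ and $\ell(v)\in\n_{y,r/2+}+\g_{y,r+}$, and then $\psi(v)=1$. The operator $d\ell_u$ commutes with the connected center of $G'$. So it preserves $\n$, which is the sum of the non-trivial weight spaces of that torus. By Lemma \ref{lem:filt}(1),
\[\ell(uv)\in\ell(u)+\n_{y,r/2+}+\g_{y,r+}.\]
Thus $\ell$ maps $PJ_{y,+}$ into $\g'_{y,0+}\oplus\n_{y,r/2+}$. It maps onto this lattice, because both sets are open and compact of the same volume. Since $h$ is invariant under translation by $\g'_{y,r+}$, we find
\[h_y(Y'+Y'')=|\ms V_y|^{1/2}\,h(Y')\,1_{\n_{y,r/2+}}(Y''),\qquad Y'\in\g'(F),\ Y''\in\n(F).\]
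Taking Fourier transforms and using Lemma \ref{lem:hensel}(3) gives
\[\check h_y(X'+X'')=\delta(Z)^{-1}\,\check h(X')\,1_{\n^*_{y,-r/2}}(X'').\]
The function $\check h_y$ is invariant under $PJ_y=PG_{y,r/2}$, because $f_y$ is a class function. By Lemma \ref{lem:hensel}(2) with $t=r/2$, the map $PJ_y\times^P\Omega\to\Omega+\n^*_{y,-r/2}$ is bijective. Therefore $\check h_y=\delta(Z)^{-1}\desc\check h$, where $\desc$ goes from $P$ to $PJ_y$. The proposition follows from \eqref{eq:ind} and transitivity.
\end{proof}

\begin{thm}\label{thm:green}
The functions $q$ are summable. For every $s\in\widehat S^\Gamma$ the Green families $Q^R$ and $Q^{R_s}$ match. Moreover $m(Q^R)=1$.
\end{thm}
\begin{proof}
The character $\phi_d$ multiplies the families for $R$ and $R_s$ by the same locally constant function of the point of $\mf s/W$, and this function is $1$ near $0$. So we may assume $\phi_d=1$. If $d=0$ then $q=\rho^G(1_0)$, and Proposition \ref{pro:dz} applies.

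Let $d>0$ and assume the theorem for $d-1$. Then $q'^*$ is summable. By Proposition \ref{pro:four} the families $\Phi[q'^*]$ for $R^{d-1}$ and $R^{d-1}\cap R_s$ match. They are supported near $Z$, by Proposition \ref{pro:step} and Lemma \ref{lem:hensel}(1). The element $Z$ satisfies (L) by our choice of $a$-data. Proposition \ref{pro:step} and Lemma \ref{lem:desc} show that $q^*$ is summable and that
\[Q^R=\mc F\Desc\mc F^{-1}Q^{R^{d-1}},\]
and likewise for $R_s$. Propositions \ref{pro:descent} and \ref{pro:four} give the matching, and \S\ref{sub:four} gives $m(Q^R)=m(Q^{R^{d-1}})=1$.
\end{proof}

\section{Supercuspidal $L$-packets}\label{sec:pack}

\subsection{The character formula}

For $t\in S(F)$ put $R_t=\{\alpha\in R\mid\alpha(t)=1\}$. We absorb $\epsilon_j$ into $\phi_{-1}$ to obtain a factorization of $\theta\epsilon_j$.

\begin{pro}\label{pro:char}
The function $\tau_{j,\theta\epsilon_j}$ is summable. On the set of all strongly regular semi-simple elements,
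\[e_S(G)\,\Phi[\tau_{j,\theta\epsilon_j}]=\sum_t\Delta_{II}^R(t)\,\theta(t)\,\Desc[t\cdot Q^{R_t}]_j,\]
where $t$ runs over the topologically semi-simple elements of $S(F)$. The sum is locally finite.
\end{pro}
\begin{proof}
For each $t$ let $C$ be its connected centralizer, and let $\tau^C_t$ be the function $tu\mapsto\tau^C(u)$ supported on $t(K_C\cap C^{\tx{tu}})$. We first show by induction on $d$ that
\begin{equation}\label{eq:red}
\tau_{j,\theta}=\sum_t\zeta(t)\theta(t)\desc\tau^C_t .
\end{equation}
Both sides transform in the same way under $\phi_d$, so assume $\phi_d=1$. For $d=0$ this is \eqref{eq:dl}, because $e_S(G)/e_S(C)=\zeta(t)$ by \eqref{eq:eS} and \eqref{eq:ord}.

For $d>0$ it is enough, by transitivity, to prove for each $t$ the identity
\[(\desc\tau_t^{C'})\otimes\omega=\zeta'(t)\desc(\tau_t^{C'}\otimes\omega^C)\]
of class functions on $K_{G'}J_x$. On the left $\desc$ goes from $K_{C'}$ to $K_{G'}$. On the right it goes from $K_{C'}J_x^C$ to $K_{G'}J_x$, and $\omega^C$ is evaluated on the topologically unipotent part.

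Evaluate both sides at an element with topologically semi-simple part $\gamma_0$. Since $J_x$ is a normal pro-$p$-subgroup, the Schur--Zassenhaus theorem lets us assume $\gamma_0\in K_{G'}$. It also shows that any element conjugating $\gamma_0$ to $t$ lies in $K_{G'}J_x^C$, and that the centralizer of $t$ in $K_{G'}J_x$ is the product of its centralizers in the two factors. Both sides are thus sums over the cosets $g\in K_{G'}/K_{C'}$ with $g^{-1}\gamma_0g=t$. A topologically unipotent element of $K_{G'}$ that commutes with $t$ lies in $C'_{x,0}$, because the component group of the centralizer has order prime to $p$ and $\pi_1(C')_{I_F}$ has no $p$-torsion. The two sums now agree term by term, by Lemma \ref{lem:w2}. This proves \eqref{eq:red}.

Next we show that
\begin{equation}\label{eq:sign}
\zeta(t)\,e_S(G)/e_S(C)=\epsilon_j(t)\,\Delta_{II}^R(t).
\end{equation}
Cancel $\epsilon_\sharp(t)$ and use \eqref{eq:eS}. Both sides are then products over the symmetric orbits with $\alpha(t)\neq1$, and for these $\alpha(t)-1$ is a unit. Let $\alpha$ be unramified. By \eqref{eq:ord}, $r_\alpha/2\in\ord_x(\alpha)$ if and only if $f(\alpha)(-1)^{e_\alpha r_\alpha}=1$. The factor on the left is therefore $-f(\alpha)(-1)^{e_\alpha r_\alpha}\cdot f(\alpha)\lambda_\alpha=(-1)^{e_\alpha r_\alpha}$, and this equals $\chi'_\alpha((\alpha(t)-1)/a_\alpha)$. Let $\alpha$ be ramified. Then $\alpha(t)=-1$. The factor on the left is $f(\alpha)\lambda_\alpha$, and the one on the right is $f(\alpha)\chi'_\alpha(-2a_\alpha^{-1})$. These agree by the definition of $\chi'$.

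Apply \eqref{eq:red} to $\theta\epsilon_j$ and use \eqref{eq:sign} and $\epsilon_j^2=1$. We obtain
\[e_S(G)\tau_{j,\theta\epsilon_j}=\sum_t\Delta_{II}^R(t)\theta(t)\desc[t\cdot q^C].\]
The proposition follows from Theorem \ref{thm:green} and Lemma \ref{lem:desc}, with $\delta=1$.
\end{proof}

Let $\Phi^R_\theta$ be the family $j\mapsto e_S(G)\Phi[\tau_{j,\theta\epsilon_j}]$. The next statement requires no regularity of $\theta$.

\begin{cor}\label{cor:match}
For every factorized character $\theta$ and every $s\in\widehat S^\Gamma$, the families $\Phi_\theta^R$ and $\Phi^{R_s}_{\theta\mu_S^{-1}}$ match.
\end{cor}
\begin{proof}
By Lemma \ref{lem:nu}, $\mu_S\nu^{-1}$ is trivial on $S(F)_{0+}$. So a factorization of $\theta\mu_S^{-1}$ relative to $R_s$ is obtained from that of $\theta$ by replacing $\phi_d$ with $\phi_d\nu^{-1}$ and changing $\phi_{-1}$. This leaves the $a$-data and $\chi$-data unchanged, and it multiplies the Green families by $(\nu\circ\ell^{-1})^{-1}$. Expand both families using Proposition \ref{pro:char}. For each $t$ the two terms match, by Theorem \ref{thm:green} for $R_t$ and case (G) of Proposition \ref{pro:descent}.
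\end{proof}

\subsection{Review of the $L$-packets}\label{sub:packets}

Let $G^*$ satisfy \eqref{eq:hyp}. Let $\varphi$ be a regular supercuspidal parameter \cite[\S5]{Kal19}, or more generally one of the supercuspidal parameters treated in \cite[\S4]{Kal21}. It determines a tame torus $S$ with a root system $R$ as above, the chain $(R^i)$, and the $\chi$-data $\chi'$. The latter give an $L$-embedding ${}^LS\to{}^LG^*$ through which $\varphi$ factors, and hence a character $\theta$ of $S(F)$.

For a rigid inner twist $G$ of $G^*$ \cite{Kal16} and $j\in\mc J(G)$ put
\[\pi_j=\pi_{(j,\theta\epsilon_j)}.\]
If $p$ divides $|\pi_1(G_{\tx{der}})|$, then $\pi_j$ is defined by descent from a tame $z$-extension. The packet $\Pi_\varphi$ consists of the irreducible constituents of the $\pi_j$. There is an inclusion $\widehat S^\Gamma\subset S_\varphi$. For regular $\varphi$ it is an equality, and the $\pi_j$ are irreducible and pairwise inequivalent.

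In \cite{Kal21} the $\pi_j$ are described using the twisted Yu construction and different $\chi$-data $\chi''$. The result is the same. Indeed, the twisting character restricts to $\epsilon_\sharp\epsilon_f\epsilon_\flat$ on $S(F)$, and passing from $\chi''$ to $\chi'$ multiplies $\theta$ by $\epsilon_\flat$ \cite[\S3 and \S4.2]{FKS23}.

Fix a pinning of $G^*$, with Whittaker datum $\w$ as in \S\ref{sub:four}; every Whittaker datum arises in this way. Let $j_\w\in\mc J(G^*)$ be the embedding whose splitting invariant for $(a_\alpha)$ is trivial in $H^1(F,S)$. It exists and is unique. Indeed, $\mc J(G^*)$ is a torsor under the image of $H^1(F,S_{\tx{sc}})$, the splitting invariant lies in this image, and it is translated accordingly \cite[\S2.3]{LS87}.

Let $\dot s\in S_\varphi^+$ have image $s\in\widehat S^\Gamma$, and let $\Phi_{\pi_j}$ be the normalized character of $\pi_j$. As in \cite[\S6.3]{Kal19} and \cite[\S4.4]{FKS23}, the endoscopic virtual character of the packet on $G(F)$ is
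\[\Phi_\varphi^{\dot s}=e(G)\sum_{j\in\mc J(G)}\la\inv(j_\w,j),\dot s\ra\,\Phi_{\pi_j}.\]
For $\dot s=1$ we write $S\Phi_\varphi$.

Let $(H,\dot s,\eta)$ be the endoscopic datum attached to $(\varphi,\dot s)$, with $\varphi=\eta\circ\varphi_H$. An $L$-embedding $\eta$ exists if $G^*_{\tx{der}}$ is simply connected \cite{Lan79}. In general one passes to a $z$-extension, and the identity below is to be read there. The group $H$ is the quasi-split $R_s$-group. The torus of $\varphi_H$ is again $S$, and by the definition of $\Delta_{III_2}$ its character is $\theta\mu_S^{-1}$. Let $\Delta_\w$ be the transfer factor normalized by $\w$ and the rigid inner twist \cite[\S5.3]{Kal16}, without $\Delta_{IV}$. By its definition and the choice of $j_\w$,
\begin{equation}\label{eq:dw}
\Delta_\w(j)=\epsilon_L(X^*(T_G)_\C-X^*(T_H)_\C,\Lambda)\,\la\inv(j_\w,j),\dot s\ra .
\end{equation}

\subsection{Genericity, stability and transfer}

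\begin{thm}\label{thm:main}
Let $F$ be any finite extension of $\Q_p$, assume \eqref{eq:hyp}, and let $\varphi$ be as in \S\ref{sub:packets}.
\begin{enumerate}
\item For $j\in\mc J(G^*)$, the space of $\w$-Whittaker functionals on $\pi_j$ has dimension $1$ if $j=j_\w$ and is zero otherwise.
\item The function $S\Phi_\varphi$ takes the same value at any two stably conjugate strongly regular semi-simple elements of any two rigid inner twists of $G^*$.
\item Let $\dot s\in S_\varphi^+$ have image in $\widehat S^\Gamma$; this is no restriction if $\varphi$ is regular. For every rigid inner twist $G$ and every strongly regular semi-simple $\gamma\in G(F)$,
\[\Phi^{\dot s}_\varphi(\gamma)=\sum_{\gamma_H}\Delta_\w(\gamma_H,\gamma)\,S\Phi_{\varphi_H}(\gamma_H),\]
where $\gamma_H$ runs over the stable classes in $H(F)$ related to $\gamma$.
\end{enumerate}
\end{thm}
\begin{proof}
A tame $z$-extension $\tilde G\to G$ has simply connected derived subgroup, and $\pi_0(Z(\tilde G))=\pi_0(Z(G))$. So it satisfies (P). We have $\mc J(\tilde G)=\mc J(G)$. The characters of the $\pi_j$, their Whittaker functionals, and the quotients $\Delta(\gamma_H,\gamma)/\Delta(j)$ are all compatible with pull-back to $\tilde G$. We may therefore assume (P).

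We have $(\Phi_\theta^R)_j=e_S(G)\Phi_{\pi_j}$ and $e_S(G)=e(G)e_S(G^*)$. So (2) is the stability of $\Phi^R_\theta$, which is part of Corollary \ref{cor:match}. For (3), insert \eqref{eq:dw} into the identity \eqref{eq:match} given by that corollary, and use
\[e_S(G)\,\epsilon_L(X^*(T_G)_\C-X^*(T_H)_\C,\Lambda)=e(G)\,e_S(H).\]

We turn to (1), with $G=G^*$. Near the identity only $t=1$ contributes to Proposition \ref{pro:char}. So $\Phi_{\pi_j}=\Phi[\widehat{q_j^*}]\circ\ell$ there. Composition with $\ell\circ\exp$ does not change the coefficients of a nilpotent expansion. Indeed, the Fourier transforms of nilpotent orbital integrals are homogeneous, locally constant on the regular set and linearly independent, and $c^{-2}\ell(\exp(c^2Y))\to Y$ as $c\to0$. By \eqref{eq:cw}, the dimension of the space of Whittaker functionals on $\pi_j$ is
\[n_j=\int_{(\mf s^*/W)(F)}\Phi[q_j^*](X_\w)\,dX.\]

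Let $s\in\widehat S^\Gamma$, and normalize $\Delta$ on $\g^*$ by the pinning. Then $\Delta(j)=\la\inv(j_\w,j),s\ra$. Taking $b_\alpha=\la X,H_\alpha\ra$ in \eqref{eq:tf} shows that $\Delta(X_H,X_\w)=1$. The families $\mc F^{-1}Q^R$ and $\mc F^{-1}Q^{R_s}$ match, by Theorem \ref{thm:green} and Proposition \ref{pro:four}. Integrating \eqref{eq:match} over the classes $X_\w$ gives
\[\sum_{j\in\mc J(G^*)}\la\inv(j_\w,j),s\ra\,n_j=m(Q^{R_s})=1 .\]
This holds for all $s$. The map $j\mapsto\inv(j_\w,j)\in H^1(F,S)$ is injective, and $H^1(F,S)$ is dual to $\pi_0(\widehat S^\Gamma)$. Fourier inversion gives $n_{j_\w}=1$ and $n_j=0$ for $j\neq j_\w$.
\end{proof}

\begin{thebibliography}{FKS23}
\small
\bibitem[AD02]{AD02} J.~Adler and S.~DeBacker, \emph{Some applications of Bruhat--Tits theory to harmonic analysis on the Lie algebra of a reductive $p$-adic group}, Michigan Math. J. \textbf{50} (2002).
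\bibitem[AS09]{AS09} J.~Adler and L.~Spice, \emph{Supercuspidal characters of reductive $p$-adic groups}, Amer. J. Math. \textbf{131} (2009).
\bibitem[BP21]{BP21} R.~Beuzart-Plessis, \emph{A new proof of the Jacquet--Rallis fundamental lemma}, Duke Math. J. \textbf{170} (2021).
\bibitem[CF26]{CF26} S.~Cotner and T.~Feng, \emph{Local Langlands functoriality for Yu's supercuspidals I, II}, arXiv:2609.16381, arXiv:2609.16387.
\bibitem[CO25]{CO25} C.~Chan and M.~Oi, \emph{Green functions for positive-depth Deligne--Lusztig induction}, arXiv:2506.04449.
\bibitem[DR09]{DR09} S.~DeBacker and M.~Reeder, \emph{Depth-zero supercuspidal $L$-packets and their stability}, Ann. of Math. \textbf{169} (2009).
\bibitem[DR10]{DR10} S.~DeBacker and M.~Reeder, \emph{On some generic very cuspidal representations}, Compos. Math. \textbf{146} (2010).
\bibitem[DS18]{DS18} S.~DeBacker and L.~Spice, \emph{Stability of character sums for positive-depth, supercuspidal representations}, J. Reine Angew. Math. \textbf{742} (2018).
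\bibitem[FK26]{FK26} J.~Fintzen and T.~Kaletha, \emph{Supercuspidal representations and types via double covers and the Fourier--Weil representation}, arXiv:2611.31396.
\bibitem[FKS23]{FKS23} J.~Fintzen, T.~Kaletha and L.~Spice, \emph{A twisted Yu construction, Harish-Chandra characters, and endoscopy}, Duke Math. J. \textbf{172} (2023).
\bibitem[Fu24]{Fu24} C.~Fu, \emph{Stability of elliptic Harish-Chandra characters}, preprint.
\bibitem[G\'er77]{Ger77} P.~G\'erardin, \emph{Weil representations associated to finite fields}, J. Algebra \textbf{46} (1977).
\bibitem[HC70]{HC70} Harish-Chandra, \emph{Harmonic analysis on reductive $p$-adic groups}, Lecture Notes in Math. 162, Springer, 1970.
\bibitem[HC99]{HC99} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, Univ. Lecture Ser. 16, Amer. Math. Soc., 1999.
\bibitem[Her13]{Her13} S.~Herpel, \emph{On the smoothness of centralizers in reductive groups}, Trans. Amer. Math. Soc. \textbf{365} (2013).
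\bibitem[HM08]{HM08} J.~Hakim and F.~Murnaghan, \emph{Distinguished tame supercuspidal representations}, Int. Math. Res. Pap. (2008).
\bibitem[Kal15]{Kal15} T.~Kaletha, \emph{Epipelagic $L$-packets and rectifying characters}, Invent. Math. \textbf{202} (2015).
\bibitem[Kal16]{Kal16} T.~Kaletha, \emph{Rigid inner forms of real and $p$-adic groups}, Ann. of Math. \textbf{184} (2016).
\bibitem[Kal19]{Kal19} T.~Kaletha, \emph{Regular supercuspidal representations}, J. Amer. Math. Soc. \textbf{32} (2019); arXiv:1602.03144.
\bibitem[Kal21]{Kal21} T.~Kaletha, \emph{Supercuspidal $L$-packets}, arXiv:1912.03274.
\bibitem[KM06]{KM06} J.-L.~Kim and F.~Murnaghan, \emph{$K$-types and $\Gamma$-asymptotic expansions}, J. Reine Angew. Math. \textbf{592} (2006).
\bibitem[Kot82]{Kot82} R.~Kottwitz, \emph{Rational conjugacy classes in reductive groups}, Duke Math. J. \textbf{49} (1982).
\bibitem[Kot86]{Kot86} R.~Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. \textbf{275} (1986).
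\bibitem[Kot99]{Kot99} R.~Kottwitz, \emph{Transfer factors for Lie algebras}, Represent. Theory \textbf{3} (1999).
\bibitem[KS12]{KS12} R.~Kottwitz and D.~Shelstad, \emph{On splitting invariants and sign conventions in endoscopic transfer}, arXiv:1201.5658.
\bibitem[KV06]{KV06} D.~Kazhdan and Y.~Varshavsky, \emph{Endoscopic decomposition of certain depth zero representations}, Studies in Lie theory, Progr. Math. 243, Birkh\"auser, 2006.
\bibitem[KV12]{KV12} D.~Kazhdan and Y.~Varshavsky, \emph{On endoscopic transfer of Deligne--Lusztig functions}, Duke Math. J. \textbf{161} (2012).
\bibitem[Lan79]{Lan79} R.~Langlands, \emph{Stable conjugacy: definitions and lemmas}, Canad. J. Math. \textbf{31} (1979).
\bibitem[Let05]{Let05} E.~Letellier, \emph{Fourier transforms of invariant functions on finite reductive Lie algebras}, Lecture Notes in Math. 1859, Springer, 2005.
\bibitem[LS87]{LS87} R.~Langlands and D.~Shelstad, \emph{On the definition of transfer factors}, Math. Ann. \textbf{278} (1987).
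\bibitem[LS90]{LS90} R.~Langlands and D.~Shelstad, \emph{Descent for transfer factors}, The Grothendieck Festschrift II, Birkh\"auser, 1990.
\bibitem[Lus90]{Lus90} G.~Lusztig, \emph{Green functions and character sheaves}, Ann. of Math. \textbf{131} (1990).
\bibitem[MW87]{MW87} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. \textbf{196} (1987).
\bibitem[Ng\^o10]{Ngo10} B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES \textbf{111} (2010).
\bibitem[She89]{She89} D.~Shelstad, \emph{A formula for regular unipotent germs}, Ast\'erisque \textbf{171--172} (1989).
\bibitem[Sho95]{Sho95} T.~Shoji, \emph{Character sheaves and almost characters of reductive groups II}, Adv. Math. \textbf{111} (1995).
\bibitem[Sol63]{Sol63} L.~Solomon, \emph{Invariants of finite reflection groups}, Nagoya Math. J. \textbf{22} (1963).
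\bibitem[Spi21]{Spi21} L.~Spice, \emph{Explicit asymptotic expansions in $p$-adic harmonic analysis II}, preprint, 2021.
\bibitem[Tho08]{Tho08} T.~Thomas, \emph{The character of the Weil representation}, J. Lond. Math. Soc. \textbf{77} (2008).
\bibitem[Wal97]{Wal97} J.-L.~Waldspurger, \emph{Le lemme fondamental implique le transfert}, Compositio Math. \textbf{105} (1997).
\bibitem[Wal06]{Wal06} J.-L.~Waldspurger, \emph{Endoscopie et changement de caract\'eristique}, J. Inst. Math. Jussieu \textbf{5} (2006).
\bibitem[Wal21]{Wal21} J.-L.~Waldspurger, \emph{Repr\'esentations et quasi-caract\`eres de niveau 0; endoscopie}, J. \'Ec. polytech. Math. \textbf{8} (2021).
\bibitem[Yu01]{Yu01} J.-K.~Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. \textbf{14} (2001).
\end{thebibliography}

\end{document}
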